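# FINITE FUNDAMENTAL GROUPS OF RATIONAL HOMOLOGY 4-SPHERES

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We show that there is no bound on the number of generators of a finite fundamental group of a topological homology 4-sphere. In contrast, the abelianization of a finite fundamental group of a rational homology 4-sphere is generated by six elements, and its odd part by five. A 2-group which needs five generators does occur. The upper bounds come from a Golod–Shafarevich inequality that takes Poincaré duality into account.

## 1. Introduction

What a homology sphere knows about its fundamental group depends very much on the dimension. In dimension three the finite groups that occur form a short list, and each of them has two generators. From dimension five on, Kervaire [11] showed that every finitely presented group with $H_1=H_2=0$ occurs. Dimension four lies in between. Hausmann and Weinberger [10] found that Kervaire's conditions no longer suffice, because the Euler characteristic and Poincaré duality restrict the homology of all finite covers.

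This leads to the question of which finite groups are fundamental groups of rational homology 4-spheres, studied by Hambleton and Kreck [9] and more recently by Adem and Hambleton [1]. Its most basic form asks how many generators such a group can need; compare [12, Problem 4.122]. For abelian groups the answer is three. There are nonabelian examples which need four, and Teichner observed that by the Golod–Shafarevich theorem [7] the *abelianization* never needs more than seven. To our knowledge these bounds had not been improved, and it was open whether there is any bound for the group itself.

All manifolds in this paper are topological, closed, connected and oriented. A 4-manifold with finite fundamental group is a rational homology sphere precisely when its Euler characteristic is 2.

**Theorem 1.** *For every $n$ the group $SL_2(5)^n$ is the fundamental group of an integral homology 4-sphere. In particular, finite fundamental groups of homology 4-spheres can need arbitrarily many generators.*

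**Theorem 2.** *Let $M$ be a 4-manifold with $\chi(M)\le 2$ and let $p$ be a prime. If $\pi_1M$ has a largest finite $p$-quotient, then $\dim H_1(M;\mathbb F_p)\le 6$. If $p$ is odd, then $\dim H_1(M;\mathbb F_p)\le 5$.*

**Theorem 3.** *There is a rational homology 4-sphere whose fundamental group is a finite 2-group which cannot be generated by four elements.*

Theorem 2 applies whenever $\pi_1M$ is finite. It also says that if the lower central series of the group of a rational homology 4-sphere stabilizes, then the maximal nilpotent quotient has six generators.

Four generators are easy to reach at every prime. Take $T\in SL_3(\mathbb Z)$ congruent to $1$ modulo $p$, with no root of unity as an eigenvalue. In its mapping torus, do surgery on the $p$-th power of a section. The result has $\chi=2$ and fundamental group $(\mathbb Z^3/(T^p-1))\rtimes\mathbb Z/p$.

Two things remain open. For nilpotent groups our theorems show that the best bound is five or six, but they do not decide between the two. Moreover, the manifolds in Theorems 1 and 3 come from Freedman's work, and we do not know whether they can be chosen smooth.

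The proof of Theorem 1 is short. It combines a realization method due to Adem and Hambleton [1] with a Künneth calculation, in the spirit of [3]. Most of our work goes into Theorem 2. The usual Golod–Shafarevich argument sees only generators and relations, but a 4-manifold also has 3-cells, dual to the generators, and these give identities among the relations. We show that the effect of these identities can be estimated from the cup product alone.

Section 2 contains this estimate. In Section 3 we prove the three theorems, assuming four Propositions, and these are proven in Section 4.

## 2. Some Golod–Shafarevich theory

Write $\mathbb F=\mathbb F_p$; homology has coefficients in $\mathbb F$ unless stated otherwise. Let $M$ be a 4-manifold whose fundamental group has a largest finite $p$-quotient $G$, and put
$$d=\dim H_1(M),\qquad \beta=\dim H_2(M)=\chi(M)-2+2d .$$
The group ring $A=\mathbb F[G]$ is local, with nilpotent augmentation ideal $I$.

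Let $M'$ be the $G$-cover of $M$. Maximality of $G$ gives $H_1(M')=0$. We will combine this vanishing with Poincaré duality, as is done for 3-manifolds in [15]. The chain complex of $M'$ is homotopy equivalent to a minimal one, with $C_i\cong A\otimes H_i(M)$ and $\partial C\subset IC$. We use two standard facts about it.

- The sequence $C_2\to C_1\to A\to\mathbb F\to0$ is exact.
- The *linear part* of $\partial$, which is the induced map $H_{i+1}(M)\to I/I^2\otimes H_i(M)=H_1(M)\otimes H_i(M)$, is up to sign dual to the cup product.

Choose elements $g_1,\dots,g_d\in G$ giving a basis of $H_1(M)$. Put $x_a=g_a-1$, and choose a basis $e_a$ of $C_1$ with $\partial e_a=x_a$. Give each $x_a$ a positive integer *weight* $w(x_a)=w(e_a)$, and let $F^nA$ be spanned by the monomials in the $x_a$ of weight at least $n$. A free module with a weighted basis is then filtered in the obvious way.

Fix $0<t<1$ and write $h(N)=\sum_i \dim N_i\,t^i$ for a finite dimensional graded vector space $N$. Put
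$$E=\mathbb F[x_1,\dots,x_d]/(x_1^p,\dots,x_d^p),\qquad |N|=h(N)/h(E).$$
An ideal of $E$ generated by one element of weight $w$ thus has size $|N|\le t^w$.

**Lemma 1.** *Let a basis $\mathcal B$ of $C_2$ be weighted so that $\partial:C_2\to C_1$ preserves the filtrations. Let $s_j\in F^{w_j}C_2$ be finitely many cycles. Select some elements of $\mathcal B$, and let $\Phi$ be the matrix whose $j$-th column lists their coefficients in the class of $s_j$ in $\mathrm{gr}_{w_j}C_2$. Assume that all entries of $\Phi$ are linear combinations of the $x_a$, and read $\Phi$ as a map $\Phi_E$ of graded free $E$-modules. Then*
$$1-\sum_a t^{w(x_a)}+\sum_{r\in\mathcal B}t^{w(r)}\;>\;|\operatorname{im}\Phi_E| .$$

With zero on the right this is the weighted Golod–Shafarevich inequality [7, 16, 5].

*Proof.* Let $P$ be the left hand side and put $B=\mathrm{gr}A$. For $n\ge1$ we have $\partial F^nC_1=F^nA$, so the sequence
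$$C_2/F^n\to C_1/F^n\to A/F^n\to\mathbb F\to0$$
is exact. The kernel of its first map contains the image of the module $Z$ spanned by the $s_j$. Count dimensions, multiply by $t^{n-1}$ and sum over $n$. This gives $h(B)P-h(\mathrm{gr}Z)\ge1$, where $Z$ carries the filtration induced from $C_2$. The module $\mathrm{gr}Z$ contains the $B$-span of the classes of the $s_j$, and this span projects onto $\operatorname{im}\Phi_B$. Hence $P>h(\operatorname{im}\Phi_B)/h(B)$.

The coproduct of $A$ preserves the filtration. So $B$ is a Hopf algebra, generated by the linearly independent primitive elements $x_a$. By [13, Theorem 6.11] it is the restricted enveloping algebra of its Lie algebra of primitives.

Filter $B$ by the length of products of primitive elements. By the Poincaré–Birkhoff–Witt theorem the associated graded algebra is a truncated polynomial algebra $E\otimes E'$. The map $\Phi_B$ raises length by at most one and induces $\Phi_E\otimes1$. The rank of a filtered map is at least that of its associated graded map, and this holds in each weight. Therefore $h(\operatorname{im}\Phi_B)\ge h(\operatorname{im}\Phi_E)h(E')$, while $h(B)=h(E)h(E')$. □

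Now let all weights be 1. Let $R$ be a graded commutative algebra over $\overline{\mathbb F}$, generated by $R_1$. Take a basis $\xi_1,\dots,\xi_n$ of $R_1$ and form $E$ over $\overline{\mathbb F}$ on the dual variables $x_1,\dots,x_n$. Define
$$\Phi_R:E\otimes R_1\to E\otimes R_2,\qquad c\otimes v\mapsto\sum_a x_ac\otimes\xi_av .$$
Grading the source by the degree in $E$, we put $\kappa(R)=|\ker\Phi_R|$. This does not depend on the basis.

The algebra we need comes from $M$. Let $V=H^1(M)$, let $U=V\cdot V\subset H^2(M)$ and put $u=\dim U$. Divide the subalgebra generated by $V$ by the radical of the pairing $\langle ab,[M]\rangle$ on it, and extend scalars to $\overline{\mathbb F}$. Call the result $R$. It is zero or satisfies Poincaré duality. The dimension $\rho$ of $R_2$ is the rank of the intersection form on $U$. Since this form is nonsingular on $H^2(M)$, we have
$$\rho\ge 2u-\beta. \tag{1}$$

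**Corollary 2.** *With $n=\dim R_1$, one has*
$$1-dt+ut^2+(\beta-u)t^3\;>\;t^3\,(n-\kappa(R)). \tag{2}$$
*In particular $1-dt+\beta t^2>0$.*

*Proof.* Choose a basis of $H_2(M)$ containing a basis of the annihilator of $U$, and lift it to $C_2$. Elements coming from the annihilator have boundary in $I^2C_1$ and get weight 3. The other $u$ elements get weight 2; we select these, and they form a basis of $U^*$.

As cycles of weight 3 we take the boundaries of lifts of the classes $v\cap[M]\in H_3(M)$, where $v$ runs through a basis of $V$. The column of $v$ is $\pm\sum_a x_a\otimes\xi_av$, where the $\xi_a\in V$ are dual to the $x_a$ and $\xi_av$ is viewed in $U^*$ through the intersection form. After extending scalars the image of $U\to U^*$ is $R_2$. So, apart from zero columns and unused variables, the matrix is $\Phi_R$, and Lemma 1 applies. □

We return to an arbitrary $R$. Call $y\in R_1$ *generic* if multiplication $y:R_1\to R_2$ has maximal rank, and if $y^2\ne0$ unless all squares in $R_1$ vanish. Generic elements form a dense open set. We write $\operatorname{ann}(y)$ for the annihilator of $y$ in $R_1$, and
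$$q=\frac{t^{p-1}}{1+t+\dots+t^{p-1}}=|x_1^{p-1}E| .$$
Note that $q\le t/(1+t)$ always, and that $q\le t^2/(1+t+t^2)$ for odd $p$.

**Lemma 3.** *Let $y$ be generic, of rank $m$, and let $n=\dim R_1$.*

(i) $\operatorname{ann}(y)R_1\subset yR_1$ *and* $\dim R_2\le m(m+1)/2$.

(ii) $n-\kappa(R)\ge m(1-q)$.

(iii) *If $\operatorname{ann}(y)\subset\langle y\rangle$, then $\kappa(R)\le t+t^{n-1}+q\,\kappa(R/(y))$.*

The bound in (i) is an elementary case of Green's restriction theorem [8].

*Proof.* (i) In a linear space of linear maps over an infinite field, every map sends the kernel of one of maximal rank into its image. This is the first claim. It shows that $R_2/yR_1$ is spanned by products of elements of $R_1/(\operatorname{ann}(y)+\langle y\rangle)$. If $y^2\ne0$, this space has dimension $m-1$. Otherwise it has dimension $m$ and the product is alternating. In both cases $\dim R_2/yR_1\le m(m-1)/2$.

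(ii) Take $\xi_1=y$ and replace $x_a$ by $\lambda x_a$ for $a\ge2$. For $\lambda\ne0$ this is an automorphism of $E$, and at $\lambda=0$ the kernel can only grow in each degree. The limit map is $x_1\otimes y$, whose kernel has size $n-m+mq$.

(iii) Again take $\xi_1=y$. Dividing $R_2$ by $\langle y^2\rangle$ can only enlarge the kernel. The quotient is the direct sum of a space with basis $y\xi_2,\dots,y\xi_n$ and a copy of $\bar R_2$, where $\bar R=R/(y)$.

Write elements of the source as $\sum c_b\otimes\xi_b$. Replace $x_a$ by $\lambda x_a$ for $a\ge2$, replace $c_1$ by $\lambda^{-1}c_1$, and divide the $\bar R_2$-component by $\lambda$. At $\lambda=0$ the kernel is given by
$$x_1c_b\pm x_bc_1=0\quad(b\ge2),\qquad \Phi_{\bar R}(c_2,\dots,c_n)=0 .$$
The first equations force $c_1\in x_1E+(x_2\cdots x_n)^{p-1}E$, an ideal of size at most $t+t^{n-1}$. The solutions with $c_1=0$ form $x_1^{p-1}\ker\Phi_{\bar R}$, which has size $q\,\kappa(\bar R)$. □

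Finally we record the possible ranks of alternating 4-forms in six variables.

**Lemma 4.** *Let $p$ be odd and let $F$ be an alternating 4-form on a 6-dimensional space $V$. The rank $\rho$ of the induced form on $\Lambda^2V$ is $0$, $6$, $10$ or $15$. If $\rho=6$, then $F$ is decomposable. If $\rho=10$, then $F=y_1\wedge y_2\wedge(x_1\wedge x_2+x_3\wedge x_4)$ in a suitable basis of $V^*$.*

*Proof.* The form $F$ is given by wedging with a bivector $\Omega\in\Lambda^2V$. Put $\Omega$ in normal form. According as its rank is $0,2,4,6$, the map $\Omega\wedge:\Lambda^2V\to\Lambda^4V$ has rank $0,6,10,15$. In the last case the determinant is $\pm2$. □

## 3. Outline of the proofs

We begin with Theorem 2. Connected sums with $\mathbb{CP}^2$ allow us to assume $\chi(M)=2$, so that $\beta=2d$.

As a warm up, here is the known bound. At $t=1/4$ the last statement of Corollary 2 reads $1-d/8>0$, so $d\le7$. We need to exclude $d=7$ for all $p$ and $d=6$ for odd $p$.

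**Case I**: $d=7$.

Take $t=0.3$, so that $q\le3/13$. The left side of (2) is $0.063\,u-0.722$.

- If $u\le11$, the left side is negative, which is impossible.
- If $u=12$, it is $0.034$. By (1) we have $\rho\ge10$, so $m\ge4$ by Lemma 3(i). By Lemma 3(ii) the right side of (2) is at least $0.027\cdot40/13>0.083$.
- If $u=13$, it is $0.097$. Now $\rho\ge12$ and $m\ge5$, so the right side is at least $0.027\cdot50/13>0.103$.

The remaining value $u=14$ needs the following result, proven in Section 4.

**Proposition 1.** *If $d=7$ and $u=14$, then $\dim R_1=7$ and a generic $y$ satisfies $\operatorname{ann}(y)\subset\langle y\rangle$.*

The algebra $\bar R=R/(y)$ then has $\dim\bar R_1=6$ and $\dim\bar R_2\ge7$. Its generic rank is thus at least 4, and Lemma 3(ii) gives $\kappa(\bar R)\le 6-40/13=38/13$. By Lemma 3(iii),
$$\kappa(R)\le 0.3+0.3^6+\tfrac3{13}\cdot\tfrac{38}{13}<1 .$$
So the right side of (2) exceeds $6\cdot0.027=0.162$, whereas the left side is $0.16$. This finishes Case I.

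**Case II**: $d=6$ and $p$ is odd.

Since $\rho\le12$, Lemma 4 leaves $\rho=0,6,10$, and (1) gives $u\le6+\rho/2$. Take $t=1/3$, so that $q\le1/13$. The left side of (2) is $(2u-15)/27$, which is negative if $\rho=0$.

If $\rho=6$, then $u\le9$ and the left side is at most $3/27$. Here $R$ is an exterior algebra on four generators. Lemma 3(iii) gives $\kappa(R)\le\frac13+\frac1{27}+\frac3{13}<1$, so the right side exceeds $3/27$.

The last possibility requires unequal weights.

**Proposition 2.** *For odd $p$ one cannot have $d=6$ and $\rho=10$.*

This proves Theorem 2. □

Both existence theorems rest on the next result. For free groups $\Lambda$ it is in essence the upper bound of Adem and Hambleton [1].

**Proposition 3.** *Let $\Lambda=\Gamma_1*\dots*\Gamma_k$, where $\Gamma_i=\mathbb Z/n_i\times\mathbb Z$ and $n_i\ge1$. Let $\Lambda\to G$ be an epimorphism onto a finite group, injective on each $\mathbb Z/n_i$, with kernel $K$. Suppose that the $G$-module $H_1(K;\mathbb F_p)$ is generated by $k$ elements for each prime $p$ dividing $|G|$. Then $G$ is the fundamental group of a rational homology 4-sphere.*

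*Proof of Theorem 1.* Let $G$ be any finite group, written as a quotient of a free group $\Lambda$ of rank $k$ with kernel $K$. For a simple $\overline{\mathbb F}_p[G]$-module $W$ put $h^i=\dim H^i(G;W)$. The 5-term exact sequence gives
$$\dim\operatorname{Hom}_G(H_1(K;\mathbb Z),W)=(k-1)\dim W+h^0-h^1+h^2 .$$
Hence $H_1(K;\mathbb F_p)$ is generated by $k$ elements if and only if
$$h^0-h^1+h^2\le\dim W\quad\text{for all simple }W. \tag{3}$$

The group $S=SL_2(5)=\langle x,y\mid x^3=y^5=(xy)^2\rangle$ has two generators and two relations, so it satisfies (3). Having two generators also gives $h^1\le\dim W$ for nontrivial simple $W$. For the trivial module $h^1=h^2=0$, since $H_1(S;\mathbb Z)=H_2(S;\mathbb Z)=0$.

A simple module for $G=S^n$ is a tensor product of $n$ simple $S$-modules. Let $j$ of the factors be nontrivial, and apply the Künneth formula.

- If $j\le1$, then (3) is inherited from $S$.
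- If $j=2$, then $h^0=h^1=0$, and $h^2$ is the product of the $h^1$ of the two factors. This is at most $\dim W$.
- If $j\ge3$, all three numbers vanish.

So Proposition 3 applies with all $n_i=1$. Since $G$ is perfect, the resulting manifold is an integral homology sphere. Finally, the $n$ projections $G\to S$ are distinct, so $G$ needs at least $\log_{120}n$ generators. □

*Proof of Theorem 3.* Let $\Lambda$ be the free product of five groups $\langle a_i\rangle\times\langle b_i\rangle\cong\mathbb Z/2\times\mathbb Z$, indexed by $i\in\mathbb Z/5$. Let $\hat\Lambda$ be its pro-2 completion and $\operatorname{Fr}(\hat\Lambda)$ the Frattini subgroup. For $f=(f_i)\in\operatorname{Fr}(\hat\Lambda)^5$, let $G(f)$ be the quotient of $\hat\Lambda$ by the closed normal subgroup generated by the five elements
$$b_i^{-1}a_{i+1}a_{i+2}f_i .$$
The $a_i$ give a basis of the Frattini quotient of $G(f)$, so this group needs exactly five generators.

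**Proposition 4.** *The group $G(f)$ is finite for almost all $f$ with respect to Haar measure.*

Choose such an $f$ and let $K$ be the kernel of $\Lambda\to G(f)$. Since $G(f)$ is a finite 2-group, the closure of $K$ in $\hat\Lambda$ is the pro-2 completion of $K$. It is normally generated by five elements, so these generate the module $H_1(K;\mathbb F_2)$. Now apply Proposition 3. □

## 4. Proofs of the Propositions

*Proof of Proposition 1.* Here $U=H^2(M)$. Therefore $\rho=14$, and $R_1$ is obtained from $V$ by dividing out the classes $v$ with $vV=0$. For odd $p$ there is no such nonzero class, by Lemma 4. For $p=2$ we show more:
$$\text{each nonzero }v\in V\text{ annihilates at most a 2-dimensional subspace of }V. \tag{4}$$

Let that subspace have dimension $a$. By the Gysin sequence the double cover defined by $v$ has $d'=6+a$. It has Euler characteristic 4, so $\beta'=2d'+2$, and its fundamental group again has a largest finite 2-quotient. Corollary 2 at $t=1/4$ gives $9/8-d'/8>0$. This proves (4), and so $\dim R_1=7$ for all $p$.

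Let $y$ be generic and put $N=\operatorname{ann}(y)$. By Lemma 3(i) we have $\dim N\le2$ and $N\cdot N\cdot R_1\subset N\cdot yR_1=0$. Duality in $R$ then gives $N\cdot N=0$. There are two cases.

**Case A**: all squares in $R_1$ vanish.

Suppose $N=\langle y,v\rangle$ has dimension 2. The alternating 3-forms $(a,b,c)\mapsto yabc$ and $(a,b,c)\mapsto vabc$ descend to the 5-dimensional space $\bar V=R_1/N$. They are given by wedging with bivectors $\Omega$ and $\Omega'$. The first form has no kernel, so in a suitable basis $\epsilon_0,\dots,\epsilon_4$ of $\bar V$ we have $\Omega=\epsilon_1\wedge\epsilon_2+\epsilon_3\wedge\epsilon_4$.

The inclusion $vR_1\subset yR_1$ says that
$$\Omega'\wedge\bar V\ \subset\ \Omega\wedge\bar V=\langle\epsilon_0\wedge\Omega\rangle\oplus\Lambda^3\langle\epsilon_1,\dots,\epsilon_4\rangle .$$
Write $\Omega'=\Omega''+\epsilon_0\wedge c$, where $\Omega''$ and $c$ do not involve $\epsilon_0$. Wedging with $\epsilon_0$ gives $\Omega''=\mu\Omega$ for a scalar $\mu$. Wedging with $\epsilon_i$, $i\ge1$, shows that $c\wedge\epsilon_i$ is a multiple of $\Omega$. Being decomposable, it is zero, and so $c=0$. Thus $v-\mu y$ annihilates $R_3$, which contradicts duality.

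**Case B**: some square is nonzero.

Then $p=2$. Let $Z\subsetneq V$ be the kernel of the squaring map. The elements of square zero in $R_1$ form the subspace $Z\otimes\overline{\mathbb F}$, and this contains $N$.

Suppose $N\ne0$. Multiplication by a generic element is then not injective on $Z\otimes\overline{\mathbb F}$, so the same holds for every element. In particular each $y\in V$ is annihilated by some nonzero $v\in Z$. Such a $v$ annihilates $0$ and itself, so by (4) it annihilates at most two elements outside $Z$. Hence $128-\#Z\le2(\#Z-1)$, which forces $\#Z=64$.

Fix $x\in V\smallsetminus Z$. Since $M$ is oriented, $Sq^1$ vanishes on $H^3(M)$. Therefore
$$x^4=Sq^1(x^3)=0,\qquad x^2ab=Sq^1(xab)=0\quad(a,b\in Z).$$
But $x^2\ne0$ pairs nontrivially with $U$, so the functional $a\mapsto x^3a$ on $Z$ is nonzero. If $v\in Z$ annihilates $y=x+z$ with $z\in Z$, then $0=y^3v=x^2(x+z)v=x^3v$. Only 31 nonzero elements $v\in Z$ satisfy this. Together they annihilate at most 62 of the 64 elements of $x+Z$, a contradiction. □

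*Proof of Proposition 2.* By Lemma 4 we can choose the generators of $G$, and name the corresponding elements of $I$ as $x_1,\dots,x_4,y_1,y_2$, so that the fourfold cup product is
$$F=y_1\wedge y_2\wedge\omega\in\Lambda^4H_1(M),\qquad\omega=x_1\wedge x_2+x_3\wedge x_4 .$$
Give the $x_i$ weight 2 and the $y_j$ weight 3. Then $I^2\subset F^4A$.

Let $\delta:H_2(M)\to\Lambda^2H_1(M)$ be dual to the cup product. Its image has dimension $u\in\{10,11\}$ and contains all double contractions of $F$. So $C_2$ has a basis consisting of:

- eight elements $r_{ji}$ with $\delta$-image $y_j\wedge x_i$, of weight 5;
- one element with image $y_1\wedge y_2$, of weight 6;
- one element with image $\omega$ and, if $u=11$, one more with image in $\Lambda^2\langle x_1,\dots,x_4\rangle$, of weight 4;
- $12-u$ elements in the kernel of $\delta$, of weight 6.

Since $I^2C_1\subset F^6C_1$, the boundary map preserves the filtrations. The left side in Lemma 1 is at most
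$$P=1-4t^2-2t^3+2t^4+8t^5+2t^6 .$$

For $v\in V$ consider the boundary of a lift of $v\cap[M]$ to $C_3$. Applying $1\otimes\delta$ to its linear part gives, up to sign, the contraction of $F$ with $v$. This determines the linear part up to terms involving $\ker\delta$. Those terms lie in $F^8C_2$, and so does $I^2C_2$. We obtain two cycles of weight 7 from the trivectors $y_j\wedge\omega$, and four cycles of weight 8 from the trivectors $y_1\wedge y_2\wedge x_i$.

Select the eight basis elements $r_{ji}$. The nonlinear terms on these have weight at least 9, so the entries of $\Phi$ are linear. Let $i\mapsto i'$ be the permutation $(12)(34)$. In coordinates $a_1,a_2,b_1,\dots,b_4\in E$ the kernel of $\Phi_E$ is given by
$$a_1x_{i'}=\pm b_iy_2,\qquad a_2x_{i'}=\pm b_iy_1\qquad(1\le i\le4).$$
It follows that $a_1\in y_2E+(x_1x_2x_3x_4)^{p-1}E$, an ideal of size at most $t^3+t^{16}$, and similarly for $a_2$. If $a_1=a_2=0$, then each $b_i$ lies in $(y_1y_2)^{p-1}E$, which has size at most $t^{12}$. Hence
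$$|\operatorname{im}\Phi_E|\ge2t^7(1-t^3-t^{16})+4t^8(1-t^{12}).$$
At $t=0.6$ this exceeds $0.110$, while $P<0.103$. This contradicts Lemma 1. □

*Proof of Proposition 3.* We first show that $L=H_1(K;\mathbb Z)$ is generated by $k$ elements over $\mathbb Z[G]$. This is a local-to-global argument of the kind introduced by Swan [14].

By the Kurosh theorem $K$ is free, so $L$ is a lattice. For a complex representation $W$ of $G$, the cocycles $\Gamma_i\to W$ form a space of dimension $\dim W$. Therefore $\operatorname{Hom}_G(L,W)=H^1(\Lambda;W)$ has dimension $(k-1)\dim W+\dim W^G$, and so
$$L\otimes\mathbb Q\cong\mathbb Q[G]^{k-1}\oplus\mathbb Q .$$

Put $m=|G|$. By hypothesis there are $l_1,\dots,l_k\in L$ generating $L/mL$. Let $L\to\mathbb Z^k$ be the projection onto the coinvariants modulo torsion, with kernel $L_0$. The images of the $l_i$ form a basis modulo $m$. After multiplying $l_1$ by an integer prime to $m$, their determinant is $1$ modulo $m$. Since $SL_k(\mathbb Z)\to SL_k(\mathbb Z/m)$ is onto, we can change the $l_i$ by elements of $mL$ so that their images are a basis of $\mathbb Z^k$. From now on we change them only by elements of $mL_0$.

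The module $L[1/m]$ is the direct sum of $\mathbb Z[1/m]^k$ and $L'=L_0[1/m]$. Modulo a prime $\ell\nmid m$ these summands have no common composition factor. It is therefore enough to make the projections of the $l_i$ generate $L'/\ell L'$ for all such $\ell$.

We arrange by induction that $L'/(l_1,\dots,l_i)$ is generated by $k-i$ elements modulo every $\ell\nmid m$ and, if $i<k$, by $k-1-i$ elements over $\mathbb Q$. For $i=0$ this follows from the description of $L\otimes\mathbb Q$.

Assume it for some $i<k$. The bound over $\mathbb Q$ then holds modulo all but finitely many $\ell$. Choose $l_{i+1}$ so that modulo each exceptional $\ell$ it belongs to a generating set of size $k-i$. If $i<k-1$, require also that over $\mathbb Q$ it belongs to a generating set of size $k-1-i$. The first requirement is a congruence condition prime to $m$, and the second is a nonempty Zariski open condition, so both can be met. This completes the induction. The $l_i$ now generate $L$ modulo every prime, and hence they generate $L$.

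The group $\Gamma_i$ is the fundamental group of the product of $S^1$ with $S^3$ or a lens space. The connected sum of these $k$ manifolds has group $\Lambda$ and Euler characteristic $2-2k$. Do surgery on $k$ disjoint circles representing elements of $K$ which map to $l_1,\dots,l_k$. The result $X$ has $\chi(X)=2$, and the kernel of $\pi_1X\to G$ is perfect.

Finally we use the 4-dimensional plus construction [6, Theorem 11.1A]: if the fundamental group of a closed 4-manifold maps onto a finite group $G$ with perfect kernel, then there is a closed topological 4-manifold with fundamental group $G$ and the same integral homology. Applied to $X$, this gives the required rational homology sphere. □

*Proof of Proposition 4.* We first show that every $G(f)$ is 2-adic analytic. Let $D_n$ be its dimension subgroups in characteristic 2. The restricted Lie algebra $\bigoplus D_n/D_{n+1}$ is generated by the classes of the $a_i$, and these satisfy
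$$a_i^{[2]}=0,\qquad[a_i,a_{i+1}+a_{i+2}]=0 .$$
So the brackets of length two are spanned by the elements $z_i=[a_i,a_{i+1}]=[a_i,a_{i+2}]$.

Since $\operatorname{ad}(a_j)^2=0$, the element $z_i$ commutes with $a_i$, $a_{i+1}$ and $a_{i+2}$. It also commutes with $a_{i-1}$, because $z_i=(a_i+a_{i+1})^{[2]}$. The brackets of length three are thus spanned by the elements $\zeta_i=[a_{i+3},z_i]$. The Jacobi identity for $a_i,a_{i+2},a_{i+3}$ reads $\zeta_i=\zeta_{i+2}$, so all $\zeta_i$ equal one element $\zeta$. Then $[a_j,\zeta]=\operatorname{ad}(a_j)^2z_{j-3}=0$ for every $j$.

All brackets of length four therefore vanish. The restricted Lie algebra is spanned by iterated squares of elements of degree at most 3, so $D_5=D_6$. A finitely generated pro-$p$ group with $D_n=D_{n+1}$ for some $n$ has finite rank [4, Theorem 11.4], and hence is $p$-adic analytic.

If $G(f)$ is infinite, it has a just infinite quotient $P$, which is analytic and generated by five elements of order at most 2. There are only countably many such $P$:

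- If the Lie algebra of $P$ is not semisimple, it has a nonzero characteristic abelian ideal. Then $P$ has a nontrivial closed abelian normal subgroup, which must be open. So $P$ is an extension of a finite group by a $\mathbb Z_2$-lattice, and there are countably many of these.
- If the Lie algebra is semisimple, then $P$ embeds as a compact open subgroup of its automorphism group. There are countably many semisimple Lie algebras over $\mathbb Q_2$, and countably many such subgroups for each.

It remains to show, for fixed $P$, that $G(f)$ maps onto $P$ with probability zero. We count epimorphisms, as is usual for random pro-$p$ groups [2].

A pro-$p$ group of finite rank has finitely many conjugacy classes of finite subgroups [4, Theorem 4.23]. Let $c$ be the number of conjugacy classes of elements of order at most 2 in $P$, and let $Q$ be a finite quotient of $P$. In $Q$ there are exactly $|Q|$ commuting pairs $(a,b)$ with $a$ in a given conjugacy class. Hence at most $(c|Q|)^5$ epimorphisms $\psi:\hat\Lambda\to Q$ lift to $P$. They fall into conjugacy classes of size $[Q:Z(Q)]$, and conjugate epimorphisms have the same kernel.

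For each $\psi$ the elements $\psi(f_i)$ are independent and uniformly distributed in $\operatorname{Fr}(Q)$, which has index at most 32. So $\psi$ factors through $G(f)$ with probability at most $(32/|Q|)^5$. Consequently the $f$ for which $G(f)$ maps onto $P$ lie in a set of measure at most
$$\frac{(32c)^5}{[Q:Z(Q)]} .$$

The index $[Q:Z(Q)]$ is unbounded as $Q$ varies. Otherwise the center of $P$ would be open, and $[P,P]$ would be finite by Schur's theorem. Since $P$ is generated by finitely many involutions, $P$ itself would then be finite. □
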